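\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\pra}{\ensuremath{\mathrm{PRA}}}
\newcommand{\ea}{\ensuremath{\mathrm{EA}}}
\newcommand{\il}{\ensuremath{\mathbf{IL}}}
\newcommand{\ilpra}{\ensuremath{\mathbf{IL}(\mathrm{PRA})}}
\newcommand{\ilm}{\ensuremath{\mathbf{IL}\mathsf{M}}}
\newcommand{\ilp}{\ensuremath{\mathbf{IL}\mathsf{P}}}
\newcommand{\Rf}{\mathsf{Rf}}
\newcommand{\Con}{\mathsf{Con}}
\newcommand{\Lad}{\mathsf{Lad}}
\newcommand{\sm}{\mathsf{sm}}
\newcommand{\loc}{\rhd^{\mathrm{loc}}}
\newcommand{\tk}{\mathrm{tk}}
\newcommand{\fr}{\mathrm{fr}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\hgt}{\mathrm{ht}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{The interpretability logic of \pra}
\author{Claude}
\date{Autonomous unpublished manuscript}
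\maketitle

\begin{abstract}
In this paper we determine \ilpra, the interpretability logic of Primitive Recursive Arithmetic. We describe a class of finite Veltman frames and prove that a modal formula belongs to \ilpra{} if and only if it is valid on that class. The size of a countermodel can be bounded effectively, so \ilpra{} is decidable. As applications we show that the extension of Zambella's principle proposed by B\'{\i}lkov\'a, de Jongh and Joosten is not a principle of \pra, hence does not follow from Beklemishev's principle, and that \ilpra{} is not contained in \ilm.
\end{abstract}

\section{Introduction}

Given a base theory $T$, write $\alpha\rhd\beta$ for the statement that $T+\alpha$ interprets $T+\beta$. The propositional laws of this relation that $T$ itself can verify form the interpretability logic of $T$. This logic is \ilm{} for Peano Arithmetic and its relatives \cite{Ber,Sha88}, and it is \ilp{} for sound finitely axiomatized theories of sufficient strength \cite{Vis90}. We refer to \cite{Vis97} for a survey.

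Primitive Recursive Arithmetic is covered by neither result. The closest earlier work on \ilpra{} is that of B\'{\i}lkov\'a, de Jongh and Joosten \cite{BJJ}. They computed the finite frame condition of Beklemishev's principle $\mathsf B$, derived Zambella's principle $\mathsf Z$ from $\mathsf B$, and left open whether a certain extension of $\mathsf Z$ is derivable too. Goris and Joosten \cite{GJ} have since found further principles that hold in all reasonable theories, and so in \pra. Upper bounds were studied by Icard and Joosten \cite{IJ}, who describe the characterization of \ilpra{} as a major open question.

\medskip

We answer this question by giving a frame condition for the whole logic (Theorem~\ref{main}), and we deduce that the logic is decidable. Two claims in the literature turn out to need correction. The extension of $\mathsf Z$ put forward in \cite{BJJ} is not valid for \pra, and the inclusion $\ilpra\subseteq\ilm$ stated in \cite{IJ} fails.

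Our frames record three features of \pra. Its $\Sigma_2$-extensions are reflexive. Its other extensions may prove consistency statements only on a cut. Finally, a Solovay function need not have a limit, as was stressed by Beklemishev and Visser \cite{BV}. We therefore add worlds that stand for the various ways of having no limit. As in Zambella's lemma on $\Pi_2$-axiomatized theories \cite{Zam,BV}, such a world collects the $\Pi_2$-properties of the worlds between which the function oscillates. Which other worlds can see it depends on how much induction they have.

Several ingredients are borrowed. Solovay functions with decreasing ranks occur in \cite{Ber,Dzh}, and frames with a single relation $S$ in \cite{Vis90}. Our way of separating global from local interpretability was suggested by Shavrukov's $\Sigma_3$-completeness theorem \cite{Sha97}. Lemma~\ref{contract} is a Herbrand argument in the style of \cite{WP}. Arranging limit behaviours in a tree is familiar from the theory of infinite games \cite{Zie}.

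\section{Arithmetic}

\subsection{Which \pra?}

We follow \cite{BJJ} and formulate \pra{} in the usual finite language of arithmetic, by iterated reflection (see \cite{Bek}). We identify $\ea=\mathrm I\Delta_0+\exp$ with a single sentence. Put $T_n:=\ea\wedge\Rf(\bar n)$, where the $\Pi_2$-formula $\Rf(m)$ expresses uniform $\Sigma_1$-reflection, or equivalently $\Pi_2$-reflection, for all $T_i$ with $i<m$. Then \pra{} is axiomatized by the $T_n$. Already $T_1$ proves the totality of the tower function $2_k(a)$, and so cut elimination.

We write $\Box,\Diamond$ for provability and consistency over \pra, and $\Box_n,\Diamond_n$ for the same over $T_n$. The code of a proof is assumed to exceed every $n$ for which $T_n$ occurs in it. Interpretability and local interpretability are
\[
\begin{array}{lll}
\alpha\rhd\beta&:=&\exists K\,\forall n\ \Box(\alpha\to(T_n\wedge\beta)^K),\\
\alpha\loc\beta&:=&\forall n\,\exists K\ \Box(\alpha\to(T_n\wedge\beta)^K),
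\end{array}
\]
where $K$ ranges over translations, and the equality axioms are counted as part of $T_n$. The axioms of the basic logic \il{} are provable for $\rhd$ in $T_1$.

\subsection{Cuts and an Orey--H\'ajek lemma}

A \emph{cut} is a formula that \ea-provably defines a nonempty initial segment closed under successor. \emph{Induction up to $a$} is induction with the conclusion restricted to arguments $\le a$. Parameters are allowed. The numbers up to which $\Sigma_r$-induction holds form a cut $J_r$. We use the following standard facts \cite{HP,Bus}, of which the first two are verifiable in $T_1$.
\begin{itemize}
\item[(F1)] For each cut $J$ and each $a$, \ea{} proves $\bar a\in J$. For each $k$ there is a cut $J'$ such that \ea{} proves $a\in J'\to 2_k(a)\in J$.
\item[(F2)] There is an elementary function $g$ such that a proof $p$ whose formulas have at most $k$ quantifier alternations can be turned into a cut-free proof below $2_{g(k)}(p)$.
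\item[(F3)] For each formula $\varphi$ there is an $r$ such that \ea{} proves: a numerical instance of $\varphi$ with a cut-free proof $p\in J_r$ is true, and it is also true in each $\Sigma_1$- or $\Pi_1$-definable initial segment that contains $p$ and is closed under $\exp$. (Use a partial truth definition and induction along $p$.)
\end{itemize}
An \emph{$n$-refutation} of $\beta$ is a cut-free proof of $\neg(T_k\wedge\beta)$ for some $k\le n$. A \emph{refutation} is an $n$-refutation for some $n$. Let $\Con^J_n(\beta)$ say that $J$ contains no $n$-refutation of $\beta$.

\begin{lemma}[in $T_1$]\label{henkin}
For each cut $J$ and sentence $\beta$ there is a translation $K$ such that, for all $n$, \ea{} proves $\Con^J_n(\beta)\to(T_n\wedge\beta)^K$.
\end{lemma}

\begin{proof}
This is Feferman's trick combined with the Interpretation Existence Lemma \cite{Vis17}. Let $V$ be the definable set of all $T_k\wedge\beta$ such that $\Con^J_k(\beta)$. Its members have a common bound on their complexity. By (F1) and (F2) there is a cut $I$ such that any proof in $I$ of a contradiction from $V$, restricted to this complexity, yields a $k$-refutation of $\beta$ in $J$, where $k$ is the largest index used. So \ea{} proves the restricted consistency of $V$ on $I$. The Henkin construction on a cut now gives a translation $K$ that satisfies those members of $V$ which lie in some shorter cut. By (F1), the code of $T_n\wedge\beta$ provably lies in that cut.
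\end{proof}

\subsection{Ladders}

A \emph{condition} is a statement of the form `$\varphi(w)$ holds for arbitrarily large $w$', where $\varphi$ is $\Sigma_1$ and may have parameters. It is \emph{met in} $(a,b]$ if some $w\in(a,b]$ satisfies $\varphi$ with a witness $\le b$. Clearly $\alpha\loc\beta$ is a condition. So is $\Rf(m)$: let $\varphi(w)$ say that the $\Sigma_1$-sentences with a $T_i$-proof $\le w$, for $i<m$, have witnesses below a common bound.

Let $\Lambda$ be a finite set of conditions. A \emph{$\Lambda$-ladder of length $L$} is a sequence of \emph{rungs} $c_0<\dots<c_L$ such that $2^{c_i}\le c_{i+1}$ and every member of $\Lambda\cup\{\Rf(1)\}$ is met in every $(c_i,c_{i+1}]$. The theory $T_1+\Lambda$ proves that for $L\in J_1$ there are $\Lambda$-ladders of length $L$ above every number. The next lemma is a kind of converse. We refer to it as \emph{contraction}.

\begin{lemma}\label{contract}
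Let $N\models T_1$ contain a $\Lambda$-ladder $c_0<\dots<c_L$. Let $\vec a\le c_0$ be a tuple that includes the parameters of $\Lambda$ and a number $e$ with $L\ge 2_k(e)$ for all standard $k$. Then there is a model $M\models T_1$ with a tuple, again denoted by $\vec a$, such that $M\models\Lambda$, full induction up to $e$ holds in $M$, and
\[
N\models\forall z{\le}c_L\ \delta(z,\vec a)\quad\Longrightarrow\quad M\models\forall z\ \delta(z,\vec a)\qquad(\delta\in\Delta_0).
\]
\end{lemma}

\begin{proof}
If not, finitely many of these requirements are inconsistent, where $\vec a$ is read as a tuple of constants. Note that $T_1$ amounts to $\exp$, $\Rf(1)$ and some $\Pi_1$-sentences true in $N$.

Work in $N$ and add the equation between the constant $e$ and its numeral. Each of the induction axioms can then be derived in about $e$ steps. So the remaining requirements lead to a contradiction by a proof of standard complexity whose size is elementary in $e$. Skolemize the bounded quantifiers by bounded minimization. Skolemize $\exp$ and the conditions by one function, to be read as `the second rung above the argument'. By (F2) and Herbrand's theorem we get a propositionally inconsistent set of instances whose terms have depth at most $2_k(e)$, with $k$ standard. A term of depth $d$ has a value below $c_{O(d)}$. Thus all the terms have values $\le c_L$ and all the instances are true, which is absurd.
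\end{proof}

\section{Modal logics and semantics}

\subsection{Veltman frames}

Modal formulas are built with Boolean connectives and $\rhd$, and $\Box A$ abbreviates $\neg A\rhd\bot$. A realization $*$ sends variables to arithmetical sentences and commutes with the connectives and with $\rhd$. The logic \ilpra{} consists of all $A$ such that $\pra\vdash A^*$ for every $*$.

A finite Veltman frame is a finite set $W$ with a strict partial order $R$ and, for each $x$, a preorder $S_x$ on $\{y\mid xRy\}$ that contains the restriction of $R$ to this set. We have $x\Vdash A\rhd B$ if for every $y\Vdash A$ with $xRy$ there is a $z\Vdash B$ with $yS_xz$.

\subsection{A frame condition for \pra}

Let $\preceq$ be a partial order on $W$ in which the elements above any point form a chain. We call its connected components \emph{blocks} and its minimal elements \emph{leaves}. Two worlds $u,y$ of one block have a least upper bound $u\sqcup y$. Let $\rho$ assign to each $y$ a leaf $\rho(y)\preceq y$. One should think of leaves as reflexive theories, and of $y'\preceq y$ as saying that $y'$ and $y$ agree on $\Sigma_1$-sentences while $y$ has all $\Pi_2$-properties of $y'$.

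Write $xR^+z$ if either $xRz$, or $z=u\sqcup y$ for a leaf $u$ and a world $y$ of the same block such that $uS_xy$ and $\rho(y)S_xu$.

\begin{definition}
A \emph{\pra-frame} is a finite Veltman frame with $\preceq$ and $\rho$ as above, and with a preorder $S$ on $W$, such that the following hold.
\begin{itemize}
\item[\textup{(P1)}] $S$ contains $R^+$, every $S_x$, and all pairs $(y,\rho(y))$. Two leaves are $S$-equivalent iff they lie in the same block.
\item[\textup{(P2)}] Worlds of one block have the same $R$-successors. If $xRy$, then $yS_x\rho(y)$ and not $yS\rho(x)$.
\item[\textup{(P3)}] If $ySxR^+z$, then $yS_wz$ for all $w$ with $wRy$, and moreover $yRz$ if $y$ is a leaf.
\item[\textup{(P4)}] If $x'\preceq x$ and $xRy_0SuSy$ for some $y_0$ and some leaf $u$, then $yS_{x'}z$ implies $yS_xz$.
\end{itemize}
\end{definition}

\begin{theorem}\label{main}
A modal formula belongs to \ilpra{} iff it is valid on all \pra-frames. If $A\notin\ilpra$, then $A$ fails on a \pra-frame whose size is bounded by a computable function of $A$. In particular, \ilpra{} is decidable.
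\end{theorem}

The two directions are Theorems~\ref{complete} and~\ref{sound} below.

\section{Arithmetical completeness}

Fix a \pra-frame. Add a new block $\{0\}$ with $0Ry$ and $0Sy$ for all old $y$, and let $S_0$ be $S$ on the old worlds. The result is again a \pra-frame.

\subsection{The Solovay function}

We define an elementary function $h$ by the fixed point lemma. At each time $s$, either $h$ is \emph{at} a world with some \emph{rank}, or it is \emph{waiting} on a \emph{commitment} $(x,y,n)$. In the first case a world $\tk(s)$ \emph{ticks}. We say that $h$ \emph{settles} at $y$ if from some time on it is at $y$ and only clause~3 below applies. We use the following sentences.
\[
\begin{array}{ll}
F_y: & \text{$h$ settles at $y$ with a rank $m$ such that $\Rf(m)$;}\\
L_x: & \text{$x$ ticks unboundedly often, and eventually all ticks are $\preceq x$;}\\
D_{x,y}: & \bigvee\{L_z\mid\text{not }yS_xz\}.
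\end{array}
\]
An \emph{option from $(u,m)$} at time $s$ is a pair $(z,m')$ such that
\begin{itemize}
\item[(O1)] $F_z$ has an $m'$-refutation $\le s$;
\item[(O2)] there are times $m>m_1\ge\dots\ge m_j=m'$, with $j\geq 1$, and worlds $u_1,\dots,u_j=z$ such that $u\,S_{\tk(m_1)}\,u_1\,S_{\tk(m_2)}\cdots S_{\tk(m_j)}\,u_j$;
\item[(O3)] $yS_xz$ for every commitment $(x,y,n)$ made before $s$ with $n\le m'$.
\end{itemize}
To \emph{take the best option} is to pick one with least $m'$ and to be at $z$ with rank $m'$ at time $s+1$. All ties are broken in a fixed way.

The function starts at $0$ with rank $0$. Suppose that at time $s$ it is at $y'$ with rank $m$, and let $u=\rho(y')$. It follows the first applicable clause.
\begin{enumerate}
\item \emph{Commit.} Suppose there are $x\succeq u$, $y$ with $xRy$, and $n$ such that
\begin{itemize}
\item[(a)] $x=u$, $n=s$, and $F_y$ has a refutation $\le s$; or
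\item[(b)] $n<s$, at every time in $[n,s)$ some world $\preceq x$ ticks, and there is a translation $K$ such that $x$ ticks at some time in $[K,n)$ and some sentence $T_j\wedge F_y\to(T_{n+1}\wedge D_{x,y})^K$ has a cut-free proof $\le s$.
\end{itemize}
Then $x$ ticks and $h$ starts waiting on $(x,y,n)$.
\item \emph{Move.} If there is an option from $(u,m)$, take the best one, say $(z,m')$. If $z$ is in the block of $u$, then $u\sqcup z$ ticks. Otherwise $u$ ticks.
\item \emph{Stay.} The world and rank remain the same. Let $s'$ be the last \emph{flag time} of the present stay or, if there is none, the time at which the last option was taken ($0$ if none was). If $2^{s'}\le s$ and $\Rf(m)$ is met in $(s',s]$, then $s$ is a flag time and $y'$ ticks. Otherwise $u$ ticks.
\end{enumerate}
If $h$ is waiting on a commitment $(x,y,n)$ made at time $t$, it takes the best option from $(y,t+1)$ as soon as there is one. We call this step the \emph{exit}.

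Some observations can be made in \ea. After a commitment $(x,y,n)$ all worlds visited are $S$-above $y$. By (P1) and (P2), the times that $h$ spends in a block form an interval, and a commitment ends this interval. So there are at most $|W|$ commitments. Ranks decrease between commitments and never exceed the time of the last commitment. Consecutive ticks within a block lie above a common leaf, so they are comparable. Hence the ticks in any interval spent in one block have a greatest element. It follows that exactly one $L_x$ holds, unless $h$ waits forever. If $h$ settles at $y$, then $L_y$ holds in case $F_y$ does, and $L_{\rho(y)}$ holds otherwise.

\begin{lemma}[in \ea]\label{rank}
If $h$ settles at $y\neq0$ with rank $m$, then $\neg\Rf(m+1)$.
\end{lemma}

\begin{proof}
Let the last option be taken at time $s$. The theory $T_m$ proves $\neg F_y$ and $\Rf(\bar m)$, and it verifies what $h$ does up to time $s+1$. So it proves the false $\Sigma_1$-sentence that $h$ moves or commits after $s$.
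\end{proof}

\subsection{When there is no limit}

Let $J=J_r$, with $r\ge1$ so large that (F3) applies to refutations of the sentences $F_y$. Call a time \emph{$z$-sensitive} if $h$ is then at a world $y$ with $yRz$, or is waiting on some $(x,y,n)$ with $yS_xz$. By (P2) and (P3), the $z$-sensitive times form an initial segment.

\begin{lemma}[in \ea]\label{descent}
If $h$ moves unboundedly often and $L_z$ holds, then some $z$-sensitive time lies outside $J$.
\end{lemma}

\begin{proof}
Say that $x$ \emph{guards} $z$ if the conclusion of (P3) holds for all $y$ with $ySx$. Thus $x$ guards $z$ if $xR^+z$. By (P1), if $x'R^+x$ and $x$ guards $z$, then $x'$ guards $z$.

A \emph{sweep} is a monotone elementary function $f$, possibly with parameters, which is not eventually constant and whose values are times spent in one block. A time $s$ is \emph{swept after $i$} if $\min(f(i),f(j))\le s<\max(f(i),f(j))$ for some $j>i$. An event \emph{recurs} if for each $i$ it happens at a time swept after $i$. The worlds whose ticks recur have a greatest element, the \emph{label} of $f$. A tail of the identity function is a sweep with label $z$ along which moves recur.

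Suppose moves recur along a sweep $f$ with label $x$. Then a tail of the function $i\mapsto\text{rank at time }f(i)$ is a sweep $f'$ in an earlier block. Let $x'$ be its label. We claim that $x'R^+x$.

Pass to a tail along which all ticks swept by $f$ are $\preceq x$, all ticks swept by $f'$ are $\preceq x'$, and every leaf $\rho(y)$ that occurs, for $y$ the current world, recurs. Consider a move swept by $f$, from a world with leaf $u$ to a world $y$. The times in (O2) lie between the new and the old rank, so they are swept by $f'$. Hence $uS_{x'}yS_{x'}\rho(y)$ by (P4) and (P2). Far enough along the sweep there is such a move with $u\sqcup y=x$. Indeed, if $x$ ticks during a stay, the move that began the stay made a world $\succeq x$ tick. Since $u$ recurs, we may assume that $u$ is also the current leaf at a later swept time. Composing the moves in between gives $\rho(y)S_{x'}u$. This proves the claim.

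After at most $|W|$ applications of the claim we reach a bounded sweep $f$ along which moves do not recur and whose label guards $z$. We may assume that its values lie in a single stay, say at $y$ with rank $m$. The label is $\rho(y)$ or $y$.

Suppose the label is $\rho(y)$. Then $\rho(y)Rz$, so the last time $s$ of the stay is $z$-sensitive. The formula $\exists i\,|f(i)-f(0)|\ge a$ violates induction on $a$ up to $s+1$. Hence $s\notin J$.

Suppose the label is $y\ne\rho(y)$. Let $s$ be the time of the move or exit that began the stay. It is $z$-sensitive because $y$ guards $z$. Put $C=\{a\mid\exists i\ a\le f(i)\}$ if $f$ increases, and $C=\{a\mid\forall i\ a<f(i)\}$ if $f$ decreases. As flag times recur, the first flag time after any element of $C$ above $s$ is again in $C$. Thus $C$ contains $s$ and satisfies $\ea+\Rf(m)$. Inside $C$ the function $h$ settles at $y$, so $C$ satisfies $F_y$. But $F_y$ has an $m$-refutation $\le s$. By (F3), $s\notin J$.
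\end{proof}

\begin{lemma}[in \pra]\label{exit}
Every commitment is followed by an exit. There is a monotone elementary function $g'$ such that, for a commitment made by clause~1(b) at time $t$ with translation $K$, the exit occurs before $2_{g'(K)}(t)$.
\end{lemma}

\begin{proof}
Let $(x,y,n)$ be made at time $t$. The pair $(y,t)$ satisfies (O2) because $\tk(t)=x$, and it satisfies (O3) by (P3). So we only need a $t$-refutation of $F_y$. In case (a) one is given.

In case (b), reason in $T_{n+1}$, which knows about the commitment, and assume $L_z$. If $h$ settles at $z'$, its rank exceeds $n$ by Lemma~\ref{rank}. Then $yS_xz'$ by (O3), and $z$ is $z'$ or $\rho(z')$, so $yS_xz$. If $h$ moves unboundedly often, then $t+1$ is $z$-sensitive by Lemma~\ref{descent} and (F1). Again $yS_xz$.

Thus $T_{n+1}\vdash\neg D_{x,y}$, by a proof of fixed complexity whose size is elementary in $t$. Translate this proof by $K$ and combine it with the proof in clause~1(b). The number of quantifier alternations in the result is bounded in terms of $K$ alone. Now apply (F2).
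\end{proof}

\subsection{Verification}

\begin{lemma}\label{solovay}
\pra{} proves that exactly one $L_x$ holds, and it proves
\begin{enumerate}
\item $L_x\to\Box\bigvee_{xRy}L_y$, if $x\ne0$;
\item $L_x\to\neg(L_y\rhd D_{x,y})$, if $xRy$;
\item $L_x\to L_y\rhd L_z$, if $x\neq0$ and $yS_xz$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim follows from Lemma~\ref{exit}. Reason in $\pra+L_x$. Choose $s_0$ after the last commitment such that at every time $\ge s_0$ a world $\preceq x$ ticks.

1. Reason under the box. If $h$ moves unboundedly often and $L_y$ holds, then $s_0\in J$ is $y$-sensitive, that is, $xRy$. If $h$ settles at $y$, its rank $m$ exceeds $s_0$ by Lemma~\ref{rank}. By (O2) we have $\rho(x)\,S\,\rho(\tk(m))\,R\,y$. Hence $xRy$ and $xR\rho(y)$.

2. Suppose $K$ witnesses $L_y\rhd D_{x,y}$. Take $n>s_0$ such that $x$ ticks in $[K,n)$. As $F_y$ implies $L_y$, clause~1(b) applies at all large times. This contradicts the choice of $s_0$.

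3. We show $L_y\wedge\neg F_y\rhd F_y$ and $F_y\rhd F_z$. Let $J'$ be a cut such that $a\in J'$ implies $2_{g'(s_0)}(a)\in J$. By Lemma~\ref{henkin} it suffices to show, for each time $m\ge s_0$ at which $x$ ticks, that
\[
\Box(L_y\wedge\neg F_y\to\Con_m^J(F_y))\qquad\text{and}\qquad\Box(F_y\to\Con_m^{J'}(F_z)).
\]
Reason under the box. There we know what $h$ does up to time $m+1$, that $m\in J'$, and that $h$ can only settle with a rank $>m$.

Assume $L_y\wedge\neg F_y$, and let $q\in J$ be an $m$-refutation of $F_y$. If $h$ settles at $y'$, then $y=\rho(y')$. At all large times $(y,m)$ is then an option: (O2) holds since $yS_xy$, and (O3) passes from $y'$ to $\rho(y')$. This is impossible. So $h$ moves unboundedly often, and there is a $y$-sensitive time $s\notin J$. Consider a time in $[\max(q,m),s]$. If $h$ is at a world, clause~1(a) is available, so $h$ commits. If $h$ is waiting on a commitment made at time $t$, then $t\ge m$ and $(y,t)$ is an option, so $h$ exits. Hence $s\le\max(q,m)+2|W|$, which contradicts $s\notin J$.

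Next assume $F_y$, and let $q\in J'$ be an $m$-refutation of $F_z$. Let the last option $(y,m')$ be taken at time $s$. By (O1) and (F3), $s\notin J$, so $q<s$. Since $m'>m$ and $yS_xz$, the path in (O2) extends to one for $(z,m)$. As $(y,m')$ was the best option, $(z,m)$ violates (O3). So there is a commitment $(x_1,y_1,n)$, made at a time $t$, with $n\le m$ and not $y_1S_{x_1}z$.

If $t<s_0$, then $y_1S\rho(x)Rz$, against (P3). So $t>m$, and the commitment was made by clause~1(b), say with $K$. Since $m\in[n,t)$, we have $x\preceq x_1$, and $h$ is in the block of $x$ from $m$ until $t$. By (O3) for $(y,m')$ we have $y_1S_{x_1}y$. Therefore $yS_{x_1}z$ fails, and this has two consequences. First, $x_1\ne x$. So $x_1$ does not tick from $s_0$ on, and $K<s_0$. Second, by (P4) there is no leaf $u$ with $y_1SuSy$. So $s$ is the exit from this very commitment.

By Lemma~\ref{exit}, $s\le2_{g'(s_0)}(t)$, whence $t\notin J'$. Thus $\max(q,m)<t$. But at time $\max(q,m)$ clause~1(a) is available for $z$, so $h$ leaves the block of $x$ before $t$. This is a contradiction.
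\end{proof}

\begin{theorem}\label{complete}
Every formula of \ilpra{} is valid on all \pra-frames.
\end{theorem}

\begin{proof}
Given a valuation, put $p^*=\bigvee_{x\Vdash p}L_x$. By Lemma~\ref{solovay} and the usual induction, for $x\neq0$ the theory $\pra+L_x$ proves $A^*$ if $x\Vdash A$, and proves $\neg A^*$ otherwise. In the standard model $h$ settles, and by Lemma~\ref{rank} it settles at $0$. So $L_0$ is true, and by Lemma~\ref{solovay}(2) each $\pra+L_x$ is consistent.
\end{proof}

\section{Arithmetical soundness}

Fix a formula $A_0$ and a realization with $\pra\nvdash A_0^*$. We shall build a \pra-frame out of models of arithmetic. The construction uses three kinds of nodes. \emph{Gates} provide witnesses for failures of interpretability, \emph{simple blocks} give a world its leaf, and \emph{clusters} contain the cycles and their limits.

\subsection{Preliminaries}

Let $\Phi$ be the set of subformulas of $A_0$. A \emph{type} is a subset of $\Phi$ that respects the Boolean connectives. Let $\nu$ be the number of types. We identify a formula with its realization, and a type with the sentence saying that exactly its members of $\Phi$ are true. A set of types is \emph{closed under} $A\rhd B\in\Phi$, or under $A\loc B$, if it has a member containing $B$ whenever it has one containing $A$. Closure under a set of conditions refers to its members of this form.

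All models below satisfy $T_1$ and carry a nonstandard constant $\varepsilon$. Put $\varepsilon_i=\lfloor\varepsilon/4^i\rfloor$. For a set $\Theta$ of types, let $p_\Theta$ be the least refutation of $\neg\bigvee\Theta$, if there is one, and let $e_i(\Theta)=2_{\varepsilon_i}(p_\Theta)$. We use the statements
\[
\begin{array}{ll}
\sm_i(\Theta):&\text{$p_\Theta$ exists and $e_i(\Theta)\in J_1$;}\\
\Lad_i(\Lambda,\Theta):&\text{$p_\Theta$ exists and there are $\Lambda$-ladders of length $e_i(\Theta)$}\\
&\text{above every number.}
\end{array}
\]
The second is a condition. It implies $\Lambda$, and it follows from $\Lambda$ and $\sm_i(\Theta)$. Let $\Pi_{i,0}$ consist of the conditions $A\loc B$ for $A\rhd B\in\Phi$, and $\tau\loc\bot$ for types $\tau$. Let $\Pi_{i,k+1}$ be $\Pi_{i,k}$ together with all $\Lad_i(\Lambda,\Theta)$ for $\Lambda\subseteq\Pi_{i,k}$. These sets are finite.

An \emph{$M$-model} is a model $N\supseteq M$ such that $M\models\Box\varphi$ implies $N\models\varphi$, for standard $\varphi$ with parameters in $M$. It satisfies the $\Sigma_1$-truths of $M$, and $\Rf(n)$ for $n\in M$. By compactness, $\varphi$ has an $M$-model iff $M\models\Diamond\varphi$. Put
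\[
Y(N)=\{\tau\mid N\models\Diamond_n\tau\text{ for all }n\in M\}.
\]
Then $N\models\Box_n\bigvee Y(N)$ for some $n\in M$, and $Y(N)$ is closed under each $A\loc B$ true in $M$.

\begin{lemma}\label{leaf}
Let $\sigma$ be $\Sigma_1$ with parameters in $M$, and let $N$ be an $M$-model of $\sigma$ in which $p_\Theta$ exists. There is an $M$-model $N'$ of $\sigma\wedge\sm_i(\Theta)$, with type in $Y(N)$, such that $N\models\Lad_i(\Lambda,\Theta)$ for the set $\Lambda$ of members of $\Pi_{i,0}$ true in $N'$.
\end{lemma}

\begin{proof}
Call $\Lambda\subseteq\Pi_{i,0}$ bad if $N\not\models\Lad_i(\Lambda,\Theta)$. For bad $\Lambda$ there is a $w\in N$ such that the $\Sigma_1$-sentence $s_\Lambda$, saying that there is a $\Lambda$-ladder of length $e_i(\Theta)$ above $\bar w$, is false in $N$. By (F1), $N$ satisfies $\Box_1(\sigma\wedge\sm_i(\Theta))$ and $\Box_1(\bigwedge\Lambda\to s_\Lambda)$. By reflection in $N$, no $T_n$ with $n\in M$ proves the disjunction of the $s_\Lambda$. So for some type $\tau$ the sentence
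\[
\textstyle\psi:=\tau\wedge\sigma\wedge\sm_i(\Theta)\wedge\bigwedge_{\Lambda\text{ bad}}\neg\bigwedge\Lambda
\]
satisfies $N\models\Diamond_n\psi$ for all $n\in M$. Hence $M\models\Diamond\psi$. Take an $M$-model of $\psi$.
\end{proof}

\subsection{The plan of the construction}

We build a tree of \emph{nodes}, ordered by $\le$ with the root at the bottom. A node is either a gate or a block of worlds, ordered by $\preceq$. The block of $x$ is written $[x]$. The following data are attached.
\begin{itemize}
\item Each node $a$ has an \emph{owner} $x_a$. A block is owned by its greatest element, and a gate by a world of its parent block.
\item Each gate $\kappa$ has a set $\Theta_\kappa$ of types. Among the children of a block $c$ is a \emph{free} gate $\fr(c)$, and we write $\Theta_c$ for $\Theta_{\fr(c)}$. The other gates are \emph{proper}.
\item Each world $x$ has a model $N_x$ with type $\tau_x$, a height $\hgt(x)\in\omega$, and two nodes: its \emph{base} $b(x)$ and its \emph{level} $\ell(x)\le b(x)$. The level will determine which worlds see $x$, and the base which worlds $x$ may interpret.
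\item The \emph{clock} $\cl(x)$ is $b(x)$ if this is a gate, and $\fr(b(x))$ otherwise.
\end{itemize}
Let $[x]$ have depth $i$ in the tree. We write $\pi_x$ for the set of members of $\Pi_{i,\hgt(x)}$ true in $N_x$, and we put
\[
p_x=p_{\Theta_{\cl(x)}},\qquad e_x=e_i(\Theta_{\cl(x)}),\qquad \Lad_x=\Lad_i(\pi_x,\Theta_{\cl(x)}).
\]
An \emph{$x$-ground} is a model of $\pi_x$ in which $p_x$ exists and full induction holds up to $e'_x:=2_{\lfloor\varepsilon_i/2\rfloor}(p_x)$.

A \emph{certificate} for a node $b$ is a number that codes the following.
\begin{itemize}
\item For each $a\le b$, a $\pi_{x_a}$-ladder of length $e_{x_a}$ which lies above $\varepsilon$, above $e_{x_a}$, and above the ladders of the earlier nodes. Its rungs, counted from the top, are written $a[0]>a[1]>\cdots$.
\item For each gate $\kappa\le b$, a proof of $\bigvee\Theta_\kappa$ in $T_m$, where $m$ is the lowest rung for $\kappa$.
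\item For each block $\le b$ that carries a \emph{record} $(\tau,a,l)$, a proof of $\neg\tau$ in $T_{a[l]}$.
\end{itemize}
Records are carried by the children of gates and serve to prove termination. The existence of a certificate is a $\Sigma_1$-statement about $\varepsilon$. We maintain two invariants, where $i$ is the depth of $[x]$.
\begin{itemize}
\item[(I1)] $N_x$ satisfies $\sm_i(\Theta_{\cl(x)})$, hence $\Lad_x$, and contains a certificate for $[x]$.
\item[(I2)] If $x'$ is immediately $\preceq$-below $x$, then $\hgt(x')<\hgt(x)$ and $\Lad_{x'}\in\pi_x$. In particular, $\pi_{x'}\subseteq\pi_x$.
\end{itemize}
The root is a block with a single world $0$ of height $0$. Its base is the root and it has no level. Its model is a nonstandard elementary extension of the standard model. For every block $c$ we shall have $\Theta_c=\{\tau\mid N_{x_c}\models\Diamond\tau\}$.

\subsection{Gates}

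Let $c$ be a block of depth $i$. For each $x\in c$ and $D\in\Phi$ we give $c$ a proper gate $\kappa$ with owner $x$ and
\[
\Theta_\kappa=\{\tau\mid N_x\not\models\tau\rhd D\}.
\]
The free gate is one more gate, made in the same way from $x_c$ and $\bot$. By the axioms of \il, $\Theta_\kappa$ is closed under the $\rhd$-formulas in $\tau_x$, and none of its members contains $D$. Fix a certificate for $c$ in $N_x$.

\begin{lemma}\label{gate}
There are $n\in N_x$, a ladder for $\kappa$ in $N_x$ above $n$ as required in a certificate, and sets of types $G(\kappa,a)$ and numbers $l_a\le\nu$ for $a\le\kappa$, such that:
\begin{enumerate}
\item $G(\kappa,\kappa)=\Theta_\kappa$, and $G(\kappa,a)\supseteq G(\kappa,a')$ if $a\le a'$;
\item for $a<\kappa$, the set $G(\kappa,a)$ is closed under $\pi_{x_a}$;
\item for $\tau\in G(\kappa,a)$ and $m=a[l_a]$,
\[
\textstyle N_x\models\Diamond_m\big(\tau\wedge\sm_i(\Theta_\kappa)\wedge\Box_n\bigvee\Theta_\kappa\wedge\Box_m\neg\tau\big).
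\]
\end{enumerate}
\end{lemma}

\begin{proof}
Work in $N_x$. Take a cut $I$ such that $w\in I$ implies $2_{\varepsilon_i}(w)\in J_1$, and let $\gamma_n:=\ea\wedge\Con^I_n(\neg\bigvee\Theta_\kappa)$. Since $\neg\bigvee\Theta_\kappa\rhd D$, no $\tau\in\Theta_\kappa$ interprets $\neg\bigvee\Theta_\kappa$. By Lemma~\ref{henkin}, for each such $\tau$ and each $K$ we have $\neg\Box(\tau\to\gamma_n^K)$ for all large $n$.

The local interpretability conditions in the top $\nu+1$ steps of our ladders are met by a standard finite number of translations. Let $\mathcal K_0$ contain just the identity. Let $\mathcal K_{j+1}$ contain $\mathcal K_j$ and all translations that first apply one of these finitely many, and then, inside it, apply a member of $\mathcal K_j$ chosen according to the type that holds there. Each $\mathcal K_j$ is finite. So we can fix $n$ with $\neg\Box(\tau\to\gamma_n^K)$ for all $\tau\in\Theta_\kappa$ and all $K\in\mathcal K_{(\nu+1)(i+1)}$. The ladder for $\kappa$ exists by $\Lad_x$. Put $l_\kappa=0$.

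For $a\le c$ of depth $j$ and for $l\le\nu+1$, let
\[
G^a_l=\{\tau\mid\neg\Box_{a[l]}(\tau\to\gamma_n^K)\text{ for all }K\in\mathcal K_{(\nu+1)(j+1)-l}\}.
\]
These sets contain $\Theta_\kappa$ and grow with $l$, and $G^a_l\subseteq G^{a'}_{l'}$ if $a'<a$. Choose $l=l_a\le\nu$ with $G^a_l=G^a_{l+1}$, and call this set $G(\kappa,a)$. This gives 1.

For 2, let $A\loc B\in\pi_{x_a}$. Then $T_{a[l]}+A$ interprets $T_{a[l+1]}+B$ by one of our translations. If no type containing $B$ lies in $G^a_{l+1}$, composition shows that no type containing $A$ lies in $G^a_l$.

For 3, the identity translation gives $\Diamond_m(\tau\wedge\neg\gamma_n)$. By L\"ob's theorem,
\[
\Diamond_m(\tau\wedge\neg\gamma_n\wedge\Box_m(\tau\to\gamma_n)).
\]
Over \ea, the sentence $\neg\gamma_n$ implies $\sm_i(\Theta_\kappa)$ and $\Box_n\bigvee\Theta_\kappa$. By (F1) it also implies $\Box_m\neg\gamma_n$.
\end{proof}

For each $a\le\kappa$ and $\tau\in G(\kappa,a)$ we give $\kappa$ a child: a simple block of level $a$ with record $(\tau,a,l_a)$. Its input is obtained as follows. Let $m_0$ be the lowest rung for $a$. Let $\sigma$ say that there is a certificate for $\kappa$, together with a proof for the new record, in which the ladder for $a$ starts at or below $m_0$. By Lemma~\ref{gate}(3) and $\Sigma_1$-completeness,
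\begin{equation}\label{input}
N_x\models\Diamond_{a[l_a]}(\tau\wedge\sm_i(\Theta_\kappa)\wedge\sigma).
\end{equation}
Contract the part of the ladder for $a$ up to $a[l_a]$. This gives an $x_a$-ground $M$ that contains $m_0$ and satisfies $\Diamond(\tau\wedge\sm_i(\Theta_\kappa)\wedge\sigma)$. Let $N$ be an $M$-model of $\tau\wedge\sm_i(\Theta_\kappa)\wedge\sigma$. The input is $(a,M,m_0,N)$.

\subsection{Simple blocks}

In general, the input for a simple block $c$ of depth $i$ with parent $b$ consists of a level $a$, an $x_a$-ground $M$, a number $m_0\in M$, and an $M$-model $N$. Here $N$ satisfies $\sm_i(\Theta_b)$ and has a certificate for $b$ whose ladder for $a$ starts at or below $m_0$. It also has the proof for the record of $c$, if there is one.

The block consists of a \emph{head} $y$ of height $1$ and the leaf $\rho(y)$ of height $0$. Both have level $a$, and $b(y)=b$ while $b(\rho(y))=c$. Put $N_y=N$. Let $\sigma_c$ say that there is a certificate for $c$ whose ladder for $a$ starts at or below $m_0$. Since $N\models\Lad_y$, we have $N\models\sigma_c$. Lemma~\ref{leaf}, applied to $\sigma_c$ and $\Theta_c$, provides $N_{\rho(y)}$ and secures (I1) and (I2). Besides its gates, $c$ has one child, a cluster of level $a$.

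\subsection{Clusters}

Keep $c,a,M,m_0,N$ as above. Let $d$ be the cluster after $c$, and now let $i$ be the depth of $d$. The worlds of $d$ are produced by \emph{requests}.

A request $v$ consists of a world $x(v)\preceq x_a$, an $x(v)$-ground $M_v$, a set $Y_v$ of types, a $\Sigma_1$-sentence $\sigma$ and a $\Pi_1$-sentence $\chi$, both standard with parameters in $M_v$. We demand that $\sigma$ has a conjunct $\Box_n\bigvee Y_v$, and that the theory
\[
U=\pra+\sigma+\chi+\{\Diamond_n\tau\mid\tau\in Y_v,\ n\text{ arbitrary}\}
\]
is consistent in $M_v$. Then $U$ has $M_v$-models $N'$, and they satisfy $Y(N')=Y_v$. So $Y_v$ is closed under $\pi_{x(v)}$. Conversely, given an $x$-ground $M'$ and an $M'$-model $N'$ of some $\sigma\wedge\chi$, we get a request by taking $Y(N')$ as the set of types and adding a suitable $\Box_n\bigvee Y(N')$ to $\sigma$. We call it the request \emph{read off} from $N'$, $\sigma$ and $\chi$.

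Each request $v$ has a \emph{stack} $v_0,\dots,v_r=v$ of requests, in which $x(v_0)=x_a$ and $x(v_{j+1})$ is immediately below $x(v_j)$. The first request $v_0$ has ground $M$ and is read off from $N$, $\sigma_c$ and $\top$. Certain worlds will be given a request $v$ as their \emph{position}, and their type will then lie in $Y_v$. The leaf of $c$ has position $v_0$. Every request $v$ is processed in four steps.

\medskip\noindent
\emph{Step 1: deciding conditions.} Call a condition \emph{generic} if, for each standard $\Sigma_1$-formula $s(w)$ with parameters such that $U+\exists w\,s(w)$ is consistent in $M_v$, so is
\[
U+\exists w,w'\,(s(w)\wedge\text{the condition is met in }(w,w']).
\]
Generic conditions stay generic when $\sigma$ is consistently strengthened. Put $k=\hgt(x(v))+2$ and go through $\Pi_{i,k}$. Whenever a condition is not generic, add $\exists w\,s(w)$ to $\sigma$ for a counterexample $s$. Then $U$ proves the $\Pi_1$-sentence that the condition is never met above a $w$ with $s(w)$.

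Let $H_v$ be the set of the remaining, generic, conditions. Let $\sigma_v$ and $U_v$ be the final $\sigma$ and $U$, and let $\chi_v$ be the conjunction of $\chi$ with the $\Pi_1$-sentences just found. Then $U_v\vdash\chi_v$ in $M_v$, and
\begin{equation}\label{inH}
\text{a member of $\Pi_{i,k}$ that is true in a model of $\sigma_v\wedge\chi_v$ belongs to $H_v$.}
\end{equation}
Write $x=x(v)$. By genericity a ladder can always be consistently extended by one rung. Induction up to $e'_x$ in $M_v$ therefore yields:
\begin{equation}\label{long}
\parbox{.85\textwidth}{if $U_v+\exists w\,s(w)$ is consistent, then it is consistent with the existence of an $(H_v\cup\{\Rf(p_x)\})$-ladder of length $e'_x$ above such a $w$.}
\end{equation}

If $v=v_0$, we also put $\Theta_d=\{\tau\mid(\tau\loc\bot)\notin H_v\}$, and we add to $\sigma_v$ that there is a certificate for $d$ whose ladder for $a$ starts at or below $m_0$. Here the ladder for $d$ is an $H_{v_0}$-ladder of length $e_i(\Theta_{\cl(x_a)})$, in agreement with Step~2. The addition is consistent by \eqref{long}, and it implies that $p_{\Theta_d}$ exists. Every later $\sigma_v$ will imply $\sigma_{v_0}$.

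\medskip\noindent
\emph{Step 2: the limit.} By \eqref{long}, take an $M_v$-model $N'$ of $U_v$ with such a ladder above the parameters, above a witness of $\sigma_v$, and above $e=e_i(\Theta_{\cl(x)})$. As $d$ is deeper than $[x]$, we have $e'_x\ge2_j(e)$ for all standard $j$. So contraction gives a model of $H_v$, $\sigma_v$, $\chi_v$ and $\Rf(p_x)$ with full induction up to $e$. This is the model of a new world $\lambda_v$, called a \emph{limit}, with height $k$ and
\[
b(\lambda_v)=\ell(\lambda_v)=\cl(x).
\]
By \eqref{inH}, $\pi_{\lambda_v}=H_v$. By (F3) applied to $p_x$, the type of $\lambda_v$ lies in $\Theta_{\cl(x)}$. The world $\lambda_{v_0}$ is the greatest element of $d$. If $r>0$, we place $\lambda_v$ immediately below $\lambda_{v_{r-1}}$.

Immediately below $\lambda_v$ we place a new leaf $\rho(\lambda_v)$ with position $v$. Its model is given by Lemma~\ref{leaf} for $N'$, $\sigma_{v_0}$ and $\Theta_d$.

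\medskip\noindent
\emph{Step 3: subrequests.} Call $\tau\in Y_v$ \emph{stable for $v$} if
\[
M_v\models\Box(\tau\wedge\sm_i(\Theta_d)\wedge\sigma_v\to\chi_v).
\]
Let $x'$ be immediately below $x(v)$. By (I2), $M_v\models\Lad_{x'}$. Contract a corresponding ladder, over a tuple that contains all parameters and the stability proofs for all entries of the stack of $v$. We get an $x'$-ground in which $U_v+\chi_v$ is still consistent. Together with $Y_v$, $\sigma_v$ and $\chi_v$ it forms the \emph{subrequest} of $v$ for $x'$. Its stack extends that of $v$ by one entry.

\medskip\noindent
\emph{Step 4: states.} For each $\tau\in Y_v$ we make a world $y$, called a \emph{state of $v$}, with type $\tau$, height $1$, base $d$, level $a$ and position $v$. There are three cases.

(i) Suppose $\tau$ is stable for all of $v_0,\dots,v_r$. Since $U_v$ proves each of the sentences $\Diamond_n(\tau\wedge\sm_i(\Theta_d)\wedge\sigma_v)$, there is an $M_v$-model $N_y$ of $\tau\wedge\sm_i(\Theta_d)\wedge\sigma_v$. It satisfies $\chi_v$. We place $y$ immediately below $\lambda_v$ and give $\rho(y)$ position $v$.

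Otherwise let $u=v_j$ be the first entry for which $\tau$ is not stable. Let $N_y$ be an $M_u$-model of $\tau\wedge\sm_i(\Theta_d)\wedge\sigma_u\wedge\neg\chi_u$. The $\Pi_1$-sentence with which $u$ started is $\top$ if $j=0$, and $\chi_{v_{j-1}}$ otherwise. It holds in $N_y$, by the stability proof for $v_{j-1}$ that is present in $M_u$. As $U_u\vdash\chi_u$, we conclude that $Y(N_y)\subsetneq Y_u$.

(ii) If $j>0$, we place $y$ immediately below $\lambda_{v_{j-1}}$. We read off a new request $v'$, with $x(v')=x(u)$ and ground $M_u$, from $N_y$, $\sigma_u$ and $\chi_{v_{j-1}}$. Its stack is $v_0,\dots,v_{j-1},v'$, and we say that it \emph{replaces} $u$. We give $\rho(y)$ position $v'$.

(iii) If $j=0$, then $y$ is not put into $d$. It becomes the head of a simple block, a child of $d$, with input $(a,M,m_0,N_y)$.

In cases (i) and (ii), $\rho(y)$ is a new leaf immediately below $y$. Its model is given by Lemma~\ref{leaf} for $N_y$, $\sigma_{v_0}$ and $\Theta_d$.

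\medskip

All leaves of $d$ have height $0$, base $d$ and level $a$. Invariant (I1) holds by construction. Invariant (I2) holds below a state by Lemma~\ref{leaf}. If $z$ is immediately below $\lambda_v$, then $\Lad_z$ is true in a model of $\sigma_v\wedge\chi_v$, namely in $N_z$ or, for $z=\rho(\lambda_v)$, in the model $N'$ of Step~2. So $\Lad_z\in H_v$ by \eqref{inH}, as (I2) requires.

Finally we provide for the levels $a'<a$. Take an $M$-model $N'$ of $U_{v_0}$ and a certificate in it as given by $\sigma_{v_0}$. Choose $l\le\nu$ such that $\{\tau\mid N'\models\Diamond_{a'[l]}\tau\}$ is the same for $l$ and $l+1$, and call this set $G(d,a')$. It is closed under $\pi_{x_{a'}}$, and it shrinks as $a'$ grows. It contains $Y_{v_0}$, because the ladder for $a'$ lies below $m_0$. For $\tau\in G(d,a')$ the analogue of \eqref{input} holds in $N'$, with $\Theta_d$ and without a record. Contracting as we did there, we give $d$ a child for each such $\tau$: a simple block of level $a'$ whose head has type $\tau$.

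\begin{lemma}\label{finite}
The number of nodes and worlds is bounded by a computable function of $A_0$.
\end{lemma}

\begin{proof}
Pad the sequence $|Y_{v_0}|,\dots,|Y_{v_r}|$ of a stack with entries $\nu+1$ to length $\hgt(x_a)+1$. It decreases lexicographically when we pass to a subrequest or a replacement. So the size of a block and the number of children of a node are effectively bounded in terms of the depth. It remains to bound the length of a branch.

Suppose records $(\tau,a,l)$ and $(\tau,a',l')$ occur on a branch, in this order. The model used for the second one satisfies both $\Box_{a[l]}\neg\tau$ and $\Diamond_{a'[l']}\tau$. So $a'<a$, or else $a'=a$ and $l'>l$. Hence a type first recorded at depth $s$ is recorded at most $(\nu+1)s$ times.

Between two gates, simple blocks and clusters alternate. From one simple block to the next, either the level drops, or the level and ground are kept and the set $Y(N)$ of the head shrinks. So the distance from a gate to the next gate is effectively bounded in terms of its depth. Every child of a gate carries a record. Induction on the number of types recorded so far now gives the bound.
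\end{proof}

\begin{lemma}\label{critical}
If $\kappa$ is a gate and $\kappa\le\ell(z)$, then $\tau_z\in\Theta_\kappa$.
\end{lemma}

\begin{proof}
First let $z$ not be a limit. If $b(z)=\kappa$, then $\tau_z\in G(\kappa,\kappa)$. Otherwise $\tau_z$ lies in some $G(b,\ell(z))$ with $b>\kappa$, or in $Y(N_y)$ for the head $y$ of a simple block of level $\ell(z)$. In each case some model has a certificate for $\kappa$ and satisfies $\Diamond_m\tau_z$, where $m$ is the lowest rung for $\kappa$. Hence $\tau_z\in\Theta_\kappa$. If $z$ is a limit, then $\tau_z\in\Theta_{\ell(z)}$. So $z$ has the same type and level as the head of some child of the gate $\ell(z)$.
\end{proof}

\subsection{The frame}

For nodes, put $b\sqsubseteq b'$ if $b\le b'$, or if $b=\fr(c)$ and $c<b'$. This is a preorder, and it agrees with $\le$ when $b$ is a block or a proper gate. Define
\[
xRy\ :\Leftrightarrow\ [x]\le\ell(y),\qquad\qquad ySz\ :\Leftrightarrow\ b(y)\sqsubseteq b(z).
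\]
By induction on the depth, $\cl(x)$ is a gate below $[x]$ or the free gate of a block $\le[x]$. We shall use the following consequences of the construction.
\begin{itemize}
\item[(C1)] $\ell(y)\le b(y)\sqsubseteq[y]$, and $\ell(y)=b(y)$ only if this node is a gate.
\item[(C2)] A block or proper gate that is $\le\ell(y)$ is also $\le\ell(\rho(y))$.
\item[(C3)] If $x'\preceq x$, then $b(x)\sqsubseteq\cl(x)\sqsubseteq\cl(x')$.
\end{itemize}
In (C2) the two levels agree unless $y=\lambda_v$, and then the node in question is $\le[x(v)]\le\ell(\rho(y))$. For (C3), let $x'\prec x$. If $x'$ is not a limit, then $\cl(x')=\fr([x])$. If $x'=\lambda_v$, then $x=\lambda_u$ with $x(v)\preceq x(u)$, and we use induction on the depth.

For a request $v$ of a cluster of level $a$ and for $x\preceq x_a$, we define a request $v/x$ with $x(v/x)=x$. Start from the entry for $x\sqcup x(v)$ in the stack of $v$, and descend through subrequests until $x$ is reached. Note that $Y_v\subseteq Y_{v/x}$.

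Let $xRy$. Suppose $[x]$ has a proper gate $\kappa\le\ell(y)$ among its children such that either $x=x_\kappa$, or $x\preceq x_\kappa$ and $b(y)\neq\kappa$. Then put $a(x,y)=\kappa$. Otherwise put $a(x,y)=[x]$. For $a=a(x,y)$ we have $[x]\le a\le\ell(y)$ and $x\preceq x_a$. We define the \emph{$x$-arrows} from $y$.
\begin{itemize}
\item If $b(y)$ is a gate, they go to the heads made from $G(b(y),a)$.
\item Otherwise let $d$ be the cluster that equals or immediately follows $b(y)$. If $a$ is below the level of $d$, they go to the heads made from $G(d,a)$.
\item If $a$ is the level of $d$, then $y$ has a position $v$ in $d$, and they go to the states of $v/x$.
\end{itemize}
Each target $z$ has level $a$, so $xRz$, and it satisfies $ySz$. The set of types of the targets contains $\tau_y$. It is also closed under the $\rhd$-formulas in $\tau_x$. Indeed, their local forms belong to $\pi_x\subseteq\pi_{x_a}$, and in the one remaining case, that of $G(\kappa,\kappa)$, we have $x=x_\kappa$.

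Let $S_x$ be the preorder on $\{y\mid xRy\}$ generated by the following pairs $(y,z)$:
\begin{itemize}
\item[(S1)] those with $b(y)\sqsubseteq\ell(z)$;
\item[(S2)] those with $z=\rho(y)$;
\item[(S3)] the $x$-arrows, and also the $x'$-arrows for $x'\preceq x$ provided that $b(y)$ is not a gate with parent $[x]$.
\end{itemize}

\begin{lemma}\label{cycle}
If $xR^+w$, then $b(x)\sqsubseteq\ell(w)$.
\end{lemma}

\begin{proof}
This is clear if $xRw$. So let $w=u\sqcup z$, where $u$ is a leaf, $z\ne u$, $uS_xz$ and $\rho(z)S_xu$. There is a closed walk of generating pairs, without loops, through $u$, $z$ and $\rho(z)$, which uses the pair $(z,\rho(z))$ if $z$ is not a leaf. Its worlds are $S$-equivalent, so they all have base $d=[u]$. Hence $d$ is a cluster, say of level $a$.

By (C1), the walk contains no pair (S1). It contains no head made from some $G(d,a')$, since from such a head we can reach only heads of the same kind without changing the base. So each step is either $(y,\rho(y))$ for a state $y\in d$, or an $x'$-arrow to a state, with $x'\preceq x$ and $x'\preceq x_a$. The step leaving $u$ is of the second kind. Therefore $x$ and $x_a$ are comparable. Let $\tilde x$ be the smaller one.

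Assign to a position $v$ the sequence of the numbers $|Y_{v/x''}|$, where $x''$ runs from $x_a$ down to $\tilde x$. An $x'$-arrow changes none of these requests $v/x''$. A step $(y,\rho(y))$ changes them only if it replaces an entry whose world is $\succeq\tilde x$, and then the sequence decreases lexicographically. On a closed walk this cannot happen. So $\tilde v=v/\tilde x$ is the same for all positions $v$ on the walk. After an arrow, $\tilde v$ is in the stack of the position, and it stays there. Thus only entries after $\tilde v$ are ever replaced.

It follows that $y\preceq\lambda_{\tilde v}$ whenever $(y,\rho(y))$ is a step of the walk. Leaves are entered only by such steps, so $u,z\preceq\lambda_{\tilde v}$, and $w\preceq\lambda_{\tilde v}$. If $w$ is not a limit, it has level $a\ge[x]$ and we are done. Otherwise $w=\lambda_v$ with $x(v)\preceq\tilde x\preceq x$. Then $b(x)\sqsubseteq\cl(x(v))=\ell(w)$ by (C3).
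\end{proof}

\begin{theorem}\label{sound}
The formula $A_0$ fails on a \pra-frame whose size is bounded by a computable function of $A_0$.
\end{theorem}

\begin{proof}
By (C1), $xRy$ implies $[x]<b(y)$ and $[x]<[y]$. So $R$ is a strict partial order, and with (S1) we have a Veltman frame. Its size is bounded by Lemma~\ref{finite}.

The base of a leaf is its block. Hence (P1) follows from (C1) and Lemma~\ref{cycle}, and (P2) follows from (C1), (C2) and (S2). If $ySxR^+z$, then $b(y)\sqsubseteq\ell(z)$ by Lemma~\ref{cycle}, which gives (P3). Under the hypothesis of (P4) we have $[x]<[u]\le b(y')$ for all $y'$ with $ySy'$. So every generating pair of $S_{x'}$ that starts at such a $y'$ is one of $S_x$.

Let $x\Vdash p$ iff $p\in\tau_x$. We show by induction that $x\Vdash C$ iff $C\in\tau_x$, for $C\in\Phi$. Only $C=A\rhd D$ needs attention. If $C\in\tau_x$, $xRy$ and $A\in\tau_y$, then some $x$-arrow from $y$ leads to a world whose type contains $D$.

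If $C\notin\tau_x$, let $\kappa$ be the proper gate made from $x$ and $D$. Some type in $\Theta_\kappa$ contains $A$. So there is a head $y$ of level $\kappa$ with $A\in\tau_y$, and $xRy$. The set $\{z\mid\kappa\le\ell(z)\}$ is closed under $S_x$. For (S1) and (S2) this follows from (C1) and (C2). For (S3), every $x'$-arrow allowed from such a $z$ has $a(x',z)=\kappa$. By Lemma~\ref{critical}, all types in this set lie in $\Theta_\kappa$, so they omit $D$. Hence $x\nVdash A\rhd D$.

Finally, $N_0\models\Diamond\neg A_0$. So the head of some child of the free gate of the root refutes $A_0$.
\end{proof}

This completes the proof of Theorem~\ref{main}.

\section{Beklemishev and Zambella revisited}

Recall from \cite{BJJ} the class $\mathsf{ES}_2$. It is generated from the formulas $\Box C$ and $\neg\Box C$ by $\wedge$, $\vee$ and the passage from $A$ to $\neg(A\rhd C)$, where $C$ is arbitrary. The principle $\mathsf B$ is $A\rhd B\to A\wedge\Box C\rhd B\wedge\Box C$ for $A\in\mathsf{ES}_2$.

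\begin{lemma}\label{down}
In a model on a \pra-frame, if $A\in\mathsf{ES}_2$, $x\Vdash A$ and $x'\preceq x$, then $x'\Vdash A$.
\end{lemma}

\begin{proof}
Use induction on the formula. If $y$ witnesses $x\Vdash\neg(A\rhd C)$, then so does $\rho(y)$, by (P2) and the induction hypothesis. By (P4), $\rho(y)$ is a witness at $x'$ as well.
\end{proof}

This explains $\mathsf B$: pass from $y$ to $\rho(y)$ before applying $A\rhd B$, and use (P3). So $\rho$ plays the role of the simulation in the frame condition of \cite{BJJ}.

The \emph{extended Zambella principle} of \cite[Section 7]{BJJ} asserts $A\equiv B\to A\rhd A\wedge B$ for $A,B\in\mathsf{ES}_2$, under the boxed hypothesis that each of $A,B$ is equivalent to the negation of an $\mathsf{ES}_2$-formula.\footnote{The formula displayed there omits the negations that the accompanying text calls for. That makes it stronger, so our counterexample applies to both readings.} Here $\equiv$ is mutual interpretability. Take $A=\neg(\top\rhd p)$ and $B=\neg(\top\rhd q)$, reading $\top$ as $\Box\top$, and let
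\[
E:=\Box(A\vee B\leftrightarrow\Diamond\top)\wedge\Box\neg(A\wedge B)\wedge(A\equiv B).
\]
The formula $E$ implies $\Box(A\leftrightarrow\neg(B\vee\Box\bot))$, and symmetrically. So over \il{} the extended principle yields $E\to\Box\Box\bot$.

\begin{theorem}\label{zambella}
\begin{enumerate}
\item The formula $E\to\Box\Box\bot$ is not in \ilpra.
\item The formula $\Box E\to\Box\Box\Box\bot$ is in \ilpra{} but not in \ilm.
\end{enumerate}
\end{theorem}

\begin{proof}
1. Take three blocks: $x$ above $x'$, $\lambda$ above $a,b$, and $\mu$ above $c,d$. Put $\rho(\lambda)=a$ and $\rho(\mu)=c$. The worlds of the first block see $a,b,c,d$, and those of the second see $c,d$. Beyond what a Veltman frame requires, let $aS_xbS_xa$, $cS_ad$, $dS_bc$ and $cS_\lambda dS_\lambda c$. The only pairs in $R^+\setminus R$ are $(x,\lambda)$ and $(\lambda,\mu)$. Let $S$ be generated by the pairs listed in (P1). The only worlds $S$-below $x$ or $\lambda$ are $x$ and $\lambda$ themselves, and these are neither leaves nor $R$-successors. With this, (P1)--(P4) are immediate.

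Let $p$ hold only at $c$, and $q$ only at $d$. Among the successors of $x$, the formula $A$ holds just at $a$, and $B$ just at $b$. So $x\Vdash E\wedge\Diamond\Diamond\top$.

2. The submodel on $x,a,b,c,d$ satisfies the frame condition of $\mathsf M$, and $E$ holds at all its worlds. Adding a root $w$ with the least possible $S_w$ gives an \ilm-model of $\Box E\wedge\Diamond\Diamond\Diamond\top$.

Suppose the same formula held somewhere on a \pra-frame. By (P2) some leaf $x$ would force $E\wedge\Diamond\Diamond\top$. By $A\equiv B$ and Lemma~\ref{down} there are leaves $u_0S_xu_1S_x\cdots$ that force $A$ and $B$ in turn. As the frame is finite, $u_iS_xu_{i+1}S_xu_i$ for some $i$. So $xR^+(u_i\sqcup u_{i+1})$, and $xR(u_i\sqcup u_{i+1})$ by (P3). This join forces $\Diamond\top$, hence $A$ or $B$. By Lemma~\ref{down}, one of $u_i,u_{i+1}$ forces $A\wedge B$, contradicting $E$.
\end{proof}

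\begin{corollary}
The extended Zambella principle is not in \ilpra. In particular, it is not derivable from $\mathsf B$.
\end{corollary}

The arithmetical reason is that the Herbrand proof of Zambella's lemma applies the conservativity hypothesis once for each layer of a Herbrand disjunction. This takes $\Sigma_1$-induction. Thus $\mathrm I\Sigma_1$ proves every realization of $E\to\Box\Box\bot$, and the formalized $\Pi_2$-conservativity of $\mathrm I\Sigma_1$ over \pra{} gives another explanation of the validity in Theorem~\ref{zambella}(2). The principle $\mathsf Z$ itself, which \cite{BJJ} derives from $\mathsf B$, is not affected.

\section{The position of \ilpra}

It was known that neither \ilm{} nor \ilp{} is contained in \ilpra, and that \ilpra{} is not contained in \ilp{} \cite{Vis97,BJJ}. Theorem~\ref{zambella} settles the remaining inclusion.

\begin{corollary}
\ilpra{} is incomparable with both \ilm{} and \ilp.
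\end{corollary}

The argument for $\ilpra\subseteq\ilm$ in \cite{IJ} takes \pra{} to extend parameter-free $\Pi_1$-induction. It does not; see \cite{BV,BJJ}.

Our description of \ilpra{} is semantic. Being decidable, the logic is recursively axiomatizable, but we have not given a short list of schemata for it. Nor have we tried to optimize the bound of Lemma~\ref{finite}, so the complexity of the decision problem remains open.

\end{document}
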